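# On Tate classes and Galois monodromy in an Iwasawa tower of varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We pull back a smooth projective variety $X\to\mathbb P^1$ over $\overline{\mathbb Q}$ along $t\mapsto t^n$, as in the tower $y^2=g(x^{\ell^j})$, and study the Galois action on the new cohomology. Once $n$ is divisible by a large power of $\ell$, we prove that every Tate class is supported on fibres, and that the $\ell$-adic monodromy group contains the derived group of Katz's convolution group. One power of $\ell$ works for all algebraic members of any given family, in any dimension. This proves the Tate conjecture for the new cohomology of fibred surfaces and of Lefschetz pencils at these levels. The main tool is a propagation theorem for $\ell$-adic solutions of difference equations.

*Notation.* We fix a prime $\ell$ and write $\mathbf k=\overline{\mathbb Q}_\ell$, with completion $\mathbb C_\ell$ and $|\ell|=1/\ell$. For Hodge theory we identify $\mathbf k$ abstractly with $\mathbb C$. A variety over $\overline{\mathbb Q}$ or $\mathbf k$ has a model over a finite extension of $\mathbb Q$ or $\mathbb Q_\ell$. A subspace of its étale cohomology is *stable* if an open subgroup of the Galois group of that field preserves it. For an algebraic group $G$, we write $G'$ for the derived group of its identity component.

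## 1 Introduction

The relations that persist among the Frobenius eigenvalues of a variety, as the prime varies, are controlled by its $\ell$-adic monodromy group. This group is often known for the generic member of a family, but it is hard to say which members are exceptional. We show that the difficulty disappears high up in an Iwasawa tower.

**Example 1.** Let $g\in\overline{\mathbb Q}[x]$ be squarefree of degree $r$ with $g(0)\neq0$, and consider the curves
$$C_n:\ y^2=g(x^n).$$
A faithful character $\chi$ of $\mu_n$, with $n$ large, cuts out an $r$-dimensional subspace $V_\chi$ of $H^1(C_n)$. Asvin G [1] studied such towers over a finite field. He proved that the characteristic polynomials of Frobenius converge $\ell$-adically as $n$ runs through the powers of $\ell$, and asked what the limit remembers about the original cover. For $g=x+1$ the eigenvalues are Jacobi sums and satisfy exact identities.

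Suppose instead that $r\geq2$ and that the ratios of distinct roots of $g$ are pairwise distinct. In Section 4 we show that the monodromy group of $V_\chi$ contains $\mathrm{SL}_r$ as soon as $\ell^k\mid n$. Here $k$ depends only on $r$ and $\ell$. It does not depend on the height of $g$, on its field of definition, or on its reduction at $\ell$.

### 1.1 A description of the new cohomology

A *family* is a smooth projective morphism $\mathcal X\to S$ of pure relative dimension $m$, with $S$ of finite type over $\mathbb Q$, together with a map $f:\mathcal X\to\mathbb P^1$ that is non-constant on each component of each geometric fibre. Its *members* are the fibres $(X,f)$ over $\overline{\mathbb Q}$-points.

Put $U=f^{-1}(\mathbb G_m)$ and let $U_n\to U$ be the cover $y^n=f$. Fix a degree $i$. For a faithful character $\chi$ of $\mu_n$, let $V=V_\chi$ be the $\chi$-eigenspace of $H^i_{\text{ét}}(U_n,\mathbf k)$. For large $n$ it is pure of weight $i$.

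The tensor space $W=V^{\otimes d}\otimes(V^\vee)^{\otimes d'}$ of *type* $(d,d')$ has weight $w=(d-d')i$. By duality and the Künneth formula, it is a summand of a Tate twist of the cohomology of $U_n^{d+d'}$. On this variety we have the function
$$f_W=f(x_1)\cdots f(x_d)\,/\,f(x_{d+1})\cdots f(x_{d+d'}).$$
A tensor is *vertical* if it vanishes on the complement of finitely many fibres of $f_W$. It is *central* if it vanishes on the complement of $f_W^{-1}(1)$.

Let $G\subset\mathrm{GL}(V)$ be the group fixing all central tensors of all types. It is a geometric invariant, independent of $n$ up to isomorphism. By Proposition 2 it is the Tannakian group of a Mellin transform, the characteristic zero form of Katz's convolution group [12]. Let $\Gamma\subset\mathrm{GL}(V)$ be the identity component of the Zariski closure of the Galois image. A *Tate class* is a vector of $W(w/2)$ fixed by an open subgroup of the Galois group.

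**Theorem A.** *Fix a family, a degree $i$ and a tensor type. There is an integer $k$ such that, for every member and every $n$ divisible by $\ell^k$, every Tate class in $W$ is vertical.*

**Theorem B.** *Fix a family and a degree $i$. There is an integer $k$ such that, for every member and every $n$ divisible by $\ell^k$, the group $\Gamma$ contains $G'$ and normalizes it. In particular, if $G'$ acts irreducibly on $V$, then $\Gamma'=G'$ and the Galois representation $V$ is irreducible.*

We assume neither semisimplicity of the Galois action nor any relation to abelian varieties.

Earlier results on exceptional members leave most algebraic points undecided. Hilbert irreducibility gives generic monodromy outside a thin set. Over a curve, Cadoret and Tamagawa [4] prove finiteness of the exceptional points of bounded degree. Maulik and Poonen [17] show that the locus where the Picard number jumps is $p$-adically nowhere dense, and Baldi, Binyamini and Urbanik [2] show that Hodge generic algebraic points are dense.

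For twisted cohomology, Katz [12] shows that the convolution group governs Frobenius on average over all characters of a large finite field. Lawrence and Sawin [14] relate it to the geometric monodromy of a moving family. In cyclic towers, Xue and Zarhin [22] compute Hodge groups of superelliptic Jacobians when the polynomial has large Galois group, and Ellenberg [9] bounds Mordell–Weil ranks under hypotheses on the Galois image.

The proof treats $\chi$ as a variable $s=a/n$. The de Rham cohomology satisfies a difference equation in $s$. Its Hodge filtration is given by a formula that changes whenever $s$ crosses certain rational numbers. When $|s|$ is $\ell$-adically large, inertia at $\ell$ moves $s$ along a progression whose step is small as a real number. A Tate class obeys one formula for the Hodge filtration over many consecutive steps, and we show that it must then obey that formula forever. Positivity of Hodge bundles shows that only vertical classes can obey all the formulas at once.

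Two ideas are borrowed. The dependence of $\ell$-adic structures on the exponent goes back to Dwork's Boyarsky principle and to Coleman's work on Fermat curves. The use of a large coefficient field, together with purity of global subrepresentations, comes from Lawrence and Venkatesh [15].

### 1.2 Some questions for future work

**Question 1.** Do both theorems hold uniformly for all large $n$? Our argument needs a high power of one prime to divide $n$.

**Question 2.** Does Theorem A hold for Hodge classes? We only treat Tate classes.

**Question 3.** What survives over a fixed finite field? Our results do not decide the transcendence of the limiting eigenvalues, which is Question 1 of [1].

*Outline of the paper.* Section 2 reduces Theorems A and B to an abstract statement about $\ell$-adic sequences, Theorem 9. That statement is proved in Section 3, which is independent of the geometry. Section 4 contains the applications.

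## 2 On the cohomology of a Kummer tower

Until Section 2.5, $(X,f)$ is the fibre over a $\mathbf k$-point of $S$. *Bounded* means bounded in terms of the family, $i$, $\ell$ and the tensor type. We are free to cut $S$ into finitely many strata.

### 2.1 A difference module

After stratifying and blowing up outside $U$, we may assume that $\partial=X\setminus U$ is a relative strict normal crossings divisor. Write $\operatorname{div}f=\sum e_\alpha D_\alpha$. Let $e$ be a common multiple of the $e_\alpha$ on all strata, and put
$$\Sigma=\tfrac1e\mathbb Z,\qquad R=\mathbf k[s]\big[(s-\beta)^{-1}:\beta\in\Sigma\big].$$
An *interval* will mean a component of $\mathbb R\setminus\Sigma$.

A *difference module* is a finitely generated $R$-module with a $\mathbf k$-linear bijection $\tau$ such that $\tau\phi(s)=\phi(s+1)\tau$ for $\phi\in R$. Its torsion has finite support invariant under $s\mapsto s+1$, so the module is free. These modules form a Tannakian category, and evaluation at any $s\notin\Sigma$ is a fibre functor. We write $\delta_\lambda$ for the module $R$ with $\tau(1)=\lambda\in\mathbf k^\times$.

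Put $\nabla_s=d+s\,d\log f$ and
$$\mathcal H=\mathbb H^i\big(U,(\Omega^\bullet_U\otimes R,\nabla_s)\big),\qquad(\tau v)(s)=f\,v(s+1).$$
For any divisor $E$ supported on $\partial$, the residues of $\nabla_s$ on $\mathcal O(E)$ are units of $R$. Hence $\Omega_X^\bullet(\log\partial)(E)\otimes R$ also computes $\mathcal H$ [10, §2]. So $\mathcal H$ is a difference module in every degree, and its formation commutes with evaluation. Serre duality between $E$ and $-E-\partial$ identifies $\mathcal H^\vee$ with the module of $(X,1/f)$ in degree $2m-i$.

For $s=a/n\notin\Sigma$, the map $\omega\mapsto y^a\omega$ identifies $\mathcal H(s)$ with the subspace $H_a\subset H^i_{\rm dR}(U_n)$ on which $\zeta\in\mu_n$ acts by $\zeta^a$. The local monodromy around every $D_\alpha$ is nontrivial, so this space agrees with its compactly supported version. It is therefore pure of weight $i$, and is a quotient of the cohomology of a smooth projective equivariant compactification $X_n$ of $U_n$.

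For an interval $I$, put $E_I=\sum\lfloor se_\alpha\rfloor D_\alpha$ with $s\in I$. For rational $s\in I$, the Hodge filtration on $\mathcal H(s)$ is induced by the subcomplexes $\Omega^{\geq p}(\log\partial)(E_I)$, and the spectral sequence degenerates [10, Theorem 3.2]. Let $F_I^p\subset\mathcal H$ be the saturation of the image of the hypercohomology of this subcomplex over $R$. By degeneration, that hypercohomology is locally free near each rational $s\in I$, commutes with evaluation there, and injects into $\mathcal H(s)$. Thus $F_I^p(s)$ *is the Hodge filtration for rational $s\in I$*. We also have $\tau F^p_{I+1}=F^p_I$.

**Lemma 1.** *The module $\mathcal H$ has bounded rank. It has a basis in which $\tau$, and bases adapted to the filtrations $F_I$ with $I\subset(0,1)$, are given by matrices of rational functions of bounded degree.*

*Proof.* By Noetherian induction we may take $S$ integral and shrink it at will. Choose such bases over the function field of $S$. Only finitely many hypercohomology modules are involved, and they are finitely generated over $R\otimes\mathcal O_S$. After shrinking $S$ they are flat over $S$ and commute with base change, and the chosen bases specialize. $\square$

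We write $\mathcal W$ for the tensor construction on $\mathcal H$ corresponding to $W$, with its induced filtrations $F_I$. We write $G_s\subset\mathrm{GL}(\mathcal H(s))$ for the Tannakian group of $\mathcal H$. The *indices* of a subspace of a filtered space are the jumps of the induced filtration.

### 2.2 Vertical tensors

**Proposition 2.** *The module $\mathcal W$ has the following properties.*

1. *It is semisimple.*
2. *For rational $s\notin\Sigma$, the central tensors in $\mathcal W(s)$ are the values of $\tau$-invariant sections. The vertical tensors form the fibre of the sum of all submodules of the form $\delta_\lambda$.*
3. *Let $\mathcal B$ be a simple constituent that is not a $\delta_\lambda$. There are integers $p_I^-\leq p_I^+$ for each interval $I$, and an integer $q(\mathcal B_1)$ for each copy $\mathcal B_1\subset\mathcal W$ of $\mathcal B$, such that the smallest and largest Hodge indices of $\mathcal B_1(s)$ are $p_I^\pm+q(\mathcal B_1)$ for all rational $s\in I$. Moreover, $p_I^+>p_{I'}^-$ for some $I,I'\subset(0,1)$.*

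By (1), $G_s$ is reductive, so it is the group fixing its invariant tensors. By (2), these are the central tensors.

*Proof.* Put $Y=U^{d+d'}$. By duality and Künneth, $\mathcal W$ is a summand of
$$\mathcal T=\mathbb H^{u}\big(Y,(\Omega_Y^\bullet\otimes R,\ d+s\,d\log f_W)\big)$$
for a suitable $u$. The Hodge filtrations agree up to a fixed shift, and $\mathcal T(s)$ is pure of weight $u$.

For a holonomic $\mathcal D$-module $\mathcal M$ on $\mathbb G_m$, put $\mathfrak M(\mathcal M)=\mathcal M\otimes_{\mathbf k[s]}R$, with $s=-t\partial_t$ and $\tau=t$. This is the Mellin transform of [16]. It is exact, and its fibre at $s$ is the top de Rham cohomology of $\mathcal M\otimes t^s$. If $\mathcal M$ is simple and its transform is nonzero, then $\mathcal M$ embeds in the transform and meets every nonzero $\mathcal D$-submodule. The transform is then simple and determines $\mathcal M$. The simple module supported at $\lambda$ has transform $\delta_\lambda$.

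**Part 1.** We have $\mathcal T=\mathfrak M(\mathcal K)$, where $\mathcal K$ is a cohomology module of $(f_W)_+\mathcal O_Y$. It underlies a mixed Hodge module of weights at least $u$ [20]. Its weight $u$ part $\mathcal K_0$ is a semisimple submodule. At a rational $s$, the fibre of $\mathfrak M(\mathcal K/\mathcal K_0)$ is a quotient of $\mathcal T(s)$ with weights greater than $u$, so it vanishes. Hence $\mathcal T=\mathfrak M(\mathcal K_0)$ is semisimple.

**Part 2.** Let $Z=f_W^{-1}(\lambda)$. Every copy of $\delta_\lambda$ in $\mathcal T$ comes from a submodule of $\mathcal K_0\subset\mathcal K$ supported at $\lambda$, so it vanishes on $Y\setminus Z$.

Conversely, multiplication by the formal series $(f_W/\lambda)^{-s}$ identifies $H^u_Z(Y)$ with the twisted cohomology supported on $Z$. This gives a map
$$H^u_Z(Y)\longrightarrow\{v\in\mathcal T:\tau v=\lambda v\}.\tag{1}$$
The values of its image at $s$ are exactly the classes vanishing on $Y\setminus Z$. This proves both claims.

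**Part 3.** Here $\mathcal B$ is the transform of the middle extension of an irreducible local system $\mathbb V$. By [7, Proposition 1.13], $\mathbb V$ underlies a polarized complex variation of Hodge structure. The corresponding isotypic part of $\mathcal K_0$ is its tensor product with a complex Hodge structure $M_0$. So the isotypic part of $\mathcal T$ is $\mathcal B\otimes M_0$, with the tensor product filtration.

Each copy of $\mathcal B$ is $\mathcal B\otimes v$ for some $v\in M_0$, and we take $q$ to be the index of $v$, up to the fixed shift. The isotypic projector preserves the Hodge filtration at each rational $s\in I$, so it preserves $F_I$. Hence the Hodge numbers of $\mathcal B(s)$ depend only on $I$. This defines $p_I^\pm$.

For all rational $s$ outside finitely many classes modulo $\mathbb Z$, the space $\mathcal B(s)$ is the intersection cohomology $IH^1(\mathbb P^1,\mathbb V\otimes t^s)$. Let $p$ be the largest Hodge index of $\mathbb V$. Extend $F^p(\mathbb V\otimes t^s)$ to a subbundle $\mathcal E_s$ of the Deligne extension with residues in $(-1,0]$. By Zucker [23],
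$$F^{p+1}\mathcal B(s)=H^0(\mathbb P^1,\Omega^1\otimes\mathcal E_s).$$
The Euler characteristic of the sheaf on the right is
$$\operatorname{pardeg}F^p+\sum_x\sum_\beta|\beta|_\infty-\operatorname{rk}F^p,$$
where $\beta$ runs over the exponents of $\mathcal E_s$ at $x\in\mathbb P^1$. The parabolic degree is independent of $s$. As $s$ runs over $(0,1)$, each exponent at $0$ and at $\infty$ has average absolute value $1/2$. So the average Euler characteristic is
$$\operatorname{pardeg}F^p+\sum_{x\neq0,\infty}\sum_\beta|\beta|_\infty.$$

The parabolic degree of the top Hodge bundle is nonnegative, and vanishes only if that bundle is flat [18]. If the average were zero, then $\mathbb V=F^p$ would be unitary with trivial local monodromy at all points of $\mathbb G_m$. It would be a Kummer sheaf, and $\mathcal B$ would vanish. So the average is positive, and the index $p+1$ occurs on some interval.

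Applying this to $\mathbb V^\vee$ shows that the smallest index of $\mathbb V$ also occurs in $\mathcal B(s)$ on some interval. That index is at most $p$. $\square$

### 2.3 Localizing the cohomology

For a finite set $\Delta\subset\mathbf k^\times$ and $\rho<1$ in $|\mathbf k^\times|$, let $B$ be the union of the closed discs $|t/\lambda-1|\leq\rho$ with $\lambda\in\Delta$. Put $\Omega=f^{-1}(B)$, a rigid space over $\mathbb C_\ell$.

**Lemma 3.** *There is a bounded constant $c_0$, and for each $(X,f)$ a finite set $\Delta$, with the following property. If $s$ is rational and $|s|>c_0/\rho$, then restriction*
$$H^*(U,\nabla_s)\otimes\mathbb C_\ell\longrightarrow H^*(\Omega,\nabla_s)$$
*is an isomorphism.*

*Proof.* By Noetherian induction we may take $S$ smooth and irreducible over $\mathbf k$, and shrink it at will. Let $T\subset\mathbb G_m\times S$ be a dense open set over which $\mathcal X$ is smooth. The Gauss–Manin connections on $T$ are regular. They therefore extend to logarithmic connections on a smooth projective normal crossings compactification $\overline T$ [6].

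Choose sections $x_\alpha$ of an ample bundle on $\overline T$ with no common zero, such that these extensions are free on each open set $x_\alpha\neq0$. We can arrange that their connection matrices there have the form
$$\sum_\beta A_{\alpha\beta}\,d\log z_{\alpha\beta},$$
with $A_{\alpha\beta}$ regular and $z_{\alpha\beta}$ nonzero rational functions. The locus where $|x_\alpha|$ is largest among the chosen sections is quasi-compact. Let $c_0\geq1$ bound all the $A_{\alpha\beta}$ on these loci.

Let $\Delta$ be the fibre, over the given point of $S$, of the union of the complement of $T$ and the divisors of the $x_\alpha$ and $z_{\alpha\beta}$. After shrinking $S$ it is finite, and we add a point if it is empty.

Call an affinoid $A\subset\mathbb G_m\setminus\Delta$ *thick* if it contains the open disc $|t/t_0-1|<\rho$ around each of its points $t_0$. On such a disc the ratios $|x_\alpha/x_{\alpha'}|$ are constant. So the loci where $|x_\alpha|$ is largest cover $A$ by thick affinoids, with thick intersections.

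On each of these, Cauchy's estimate bounds the operator $t\partial_t$ and the functions $t\partial_tz_{\alpha\beta}/z_{\alpha\beta}$ by $1/\rho$. Hence $\nabla_{t\partial_t}$ has norm at most $c_0/\rho$, and $\nabla_{t\partial_t}+s$ is bijective. By gluing, it is bijective on sections over $A$. The Leray spectral sequence now gives $H^*(f^{-1}(A),\nabla_s)=0$.

Let $B'$ be the complement in $\mathbb G_m^{\rm an}$ of the open discs $|t/\lambda-1|<\rho$, for $\lambda\in\Delta$. It is an increasing union of thick affinoids, and $B\cap B'$ is thick. By Mayer–Vietoris, $H^*(U^{\rm an},\nabla_s)\cong H^*(\Omega,\nabla_s)$. Kiehl's comparison theorem [13], applied to $U_n$, identifies the left side with algebraic cohomology. $\square$

### 2.4 A local theorem

We use two facts from $p$-adic Hodge theory, with $p=\ell$.

* **(H1)** For a variety $Z$ over $\mathbf k$, we have
$$H_{\rm dR}(Z)=D_{\rm pst}(H_{\text{ét}}(Z,\mathbb Q_\ell))\otimes_{\mathbb Q_\ell^{\rm nr}}\mathbf k.$$
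This also holds with supports. It is compatible with pullbacks, products, duality and Hodge filtrations [3].
* **(H2)** The de Rham cohomology of a quasi-compact smooth dagger variety over $\mathbb C_\ell$ has a functorial $\mathbb Q_\ell^{\rm nr}$-structure, its Hyodo–Kato cohomology. For smooth projective varieties this is the structure in (H1) [5].

Thus every $\sigma\in\operatorname{Gal}(\mathbf k/\mathbb Q_\ell^{\rm nr})$ acts semilinearly on all these spaces, through the coefficients. The action commutes with pullbacks.

Suppose that $\chi(\zeta)=\zeta^a$, and put $s_0=a/n\in(0,1)$. A stable subspace $\mathcal E\subset W$ corresponds under the comparison isomorphism to a subspace $\mathbf D(\mathcal E)\subset\mathcal W(s_0)$. It is the image of $D_{\rm pst}(\mathcal E)$ under the map from $D_{\rm pst}\otimes_{\mathbb Q_\ell}\mathbf k$ to $D_{\rm pst}\otimes_{\mathbb Q_\ell^{\rm nr}}\mathbf k$.

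For $\gamma\in\operatorname{Gal}(\mathbf k/\mathbb Q_\ell)$, write $\gamma\mathcal E$ for the conjugate of $\mathcal E$ under the action on coefficients. It lies in the tensor space of $V_{\gamma\chi}$. The description of $\mathbf D$ shows that
$$\sigma\mathbf D(\mathcal E)=\mathbf D(\sigma\mathcal E)\qquad\text{for }\sigma\in\operatorname{Gal}(\mathbf k/\mathbb Q_\ell^{\rm nr}).\tag{2}$$
The comparison isomorphism respects central and vertical tensors. In particular it carries $G$ to $G_{s_0}$ over $B_{\rm dR}$.

**Theorem 4.** *There is a bounded $k$ such that the following holds whenever $\ell^k\mid n$. Let $\mathcal E\subset W$ be stable, and suppose that $\mathbf D(\gamma\mathcal E)\subset F^p$ for all $\gamma$. Then the difference submodule of $\mathcal W$ generated by $\mathbf D(\mathcal E)$ lies in $F_I^p$ for every interval $I$.*

Here the submodule generated by a subspace of $\mathcal W(s_0)$ is the one whose fibre is its $G_{s_0}$-span.

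*Proof.* We choose constants in the following order. Let $M$ bound the rank of $\mathcal W$. Let $N$ be a complexity bound for the sequences in Step 1, which depends only on Lemma 1 and the tensor type. Let $L_0$ be given by Theorem 9. Choose a power $Q$ of $\ell$ with $Q/e>L_0+M!+1$, and let $P$ be the radius given by Theorem 9. Finally, put $\rho=\ell^{-2}/P$ and choose $k$ with
$$\ell^k>\max(c_0/\rho,\ Q^2,\ eP).$$
Put $s_j=s_0+j/Q$ for $j\in\mathbb Z$. Every interval contains at least $L_0+M!$ consecutive points $s_j$.

**Step 1: an analytic trivialization.** Put $E=H^i(\Omega,\nabla_{s_0})$, which Lemma 3 identifies with $\mathcal H(s_0)\otimes\mathbb C_\ell$. Choose a centre $\lambda$ for each disc of $B$, and a root $\kappa^Q=\lambda$. We regard $\lambda$ and $\kappa$ as locally constant functions on $\Omega$. They act on $E$ by diagonal matrices $\Lambda$ and $\Theta$.

The series $(f/\lambda)^z$ converges on $\Omega$ for $|z|\leq P$. Define
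$$Y(z):\mathcal H(s_0+z)\to E,\qquad\omega\mapsto(f/\lambda)^z\omega.$$
This map is analytic in $z$. Indeed, on Čech cocycles it is a convergent power series with values in a Banach complex computing $E$. The projection from cocycles to the finite-dimensional space $E$ is continuous.

If $A(z)$ is the matrix of $f:\mathcal H(s_0+z+1)\to\mathcal H(s_0+z)$, then
$$\Lambda Y(z+1)=Y(z)A(z).$$
Since $Y(0)$ is invertible, $\det Y$ has finitely many zeros. They are invariant under $z\mapsto z+1$, so there are none.

For an interval $I\subset(0,1)$, let $\mathcal F(j)$ be the image of $F_I^p(s_j)$ in the tensor space $W(E)$ under $\Theta^jY(j/Q)$. By Lemma 1, applied to the dual system, $\mathcal F(j)$ is cut out by linear forms whose values are $(N,Q,P)$-admissible in the sense of Section 3. The bound $N$ does not depend on $Q$ or $P$.

**Step 2: the action of inertia.** Choose $b$ with $ab\equiv a+n/Q\pmod n$. Since $Q^2\mid n$, we have $ab^j\equiv a+jn/Q\pmod n$. Also $b\equiv1\pmod{n/Q}$, so some $\sigma\in\operatorname{Gal}(\mathbf k/\mathbb Q_\ell^{\rm nr})$ acts on $\mu_n$ by $b$. Then $\sigma$ carries $H_{ab^j}=\mathcal H(s_j)$ to $H_{ab^{j+1}}=\mathcal H(s_{j+1})$.

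Let $\Omega_n\subset U_n$ be the preimage of $\Omega$, with its natural dagger structure. Applying Lemma 3 to slightly larger radii shows that each $H_{ab^j}$ restricts isomorphically to the corresponding eigenspace of $H^i_{\rm dR}(\Omega_n)$. These restrictions commute with $\sigma$, by (H2) for $\Omega_n\subset X_n$.

Put
$$\psi=\kappa\,(f/\lambda)^{1/Q},\qquad\xi=y^{n/Q}/\psi.$$
Then $\xi^Q=1$, so $\xi$ is a locally constant function on $\Omega_n$ with values in $\mu_Q$. Now $\sigma$ fixes $\mu_Q$ and respects the decomposition of $\Omega_n$ into components. Hence it commutes with multiplication by $\xi$.

The operator $\tilde\sigma=\xi^{-1}\sigma$ preserves the eigenspace $H_a=E$. Moreover,
$$\xi^{-j}y^{a+jn/Q}\omega=y^a\psi^j\omega,$$
so $\xi^{-j}:\mathcal H(s_j)\to E$ is exactly $\Theta^jY(j/Q)$. Therefore, for $x\in\mathcal W(s_0)$,
$$\tilde\sigma^jx\in\mathcal F(j)\iff\sigma^jx\in F_I^p(s_j).\tag{3}$$

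**Step 3: propagation.** Replace $\mathcal E$ by the sum of its conjugates under $\operatorname{Gal}(\mathbf k/\mathbb Q_\ell(\mu_n))$. This preserves the hypothesis, and now $\sigma^Q\mathcal E=\mathcal E$.

Let $x\in\mathbf D(\mathcal E)$. By (2) and the hypothesis, the right side of (3) holds whenever $s_j\in I$. By Theorem 9 it holds for all $j$. Taking $j=Qt$ and using $\tau^tF_I=F_{I-t}$, we find
$$\mathbf D(\mathcal E)\subset F^p_{I-t}(s_0)\qquad\text{for all }t\in\mathbb Z.$$
So $\mathbf D(\mathcal E)$ lies in the intersection of the $F_I^p(s_0)$ over all intervals.

The intersection of all the submodules $F_I^p$ is a difference submodule, and it equals a finite subintersection. Its fibre is therefore the intersection of the fibres for all but finitely many $s$. Both sides are compatible with $\tau$, so they agree at every $s\notin\Sigma$, including $s_0$. $\square$

We keep $\sigma$, $s_j$ and $M$ as in this proof.

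**Lemma 5.** *If $M!$ divides $j$, then $\sigma^j$ carries the fibre at $s_0$ of each isotypic component of $\mathcal W$ to the fibre at $s_j$ of the same component.*

*Proof.* Let $\mathcal A$ be the algebra of $\tau$-invariants in $\operatorname{End}\mathcal W$. Apply (1) to this tensor type, with $\lambda=1$, and project to the summand $\operatorname{End}\mathcal W$. We obtain a surjection $H^u_Z(Y)\to\mathcal A$.

Its composite with evaluation at $s_j$ has a geometric description, up to the factor $1/n$. Lift $Z$ to the subvariety $y=1$ of the cover $y^n=f_W$, apply excision, forget supports, and project to the eigenspace. By (H1), these maps commute with $\sigma$, except that $\sigma$ moves the eigenspace from $s_j$ to $s_{j+1}$.

So the action of $\sigma$ on $H^u_Z(Y)$ descends to a semilinear bijection $\sigma_{\mathcal A}$ of $\mathcal A$ with
$$\sigma\,\alpha(s_j)\,\sigma^{-1}=(\sigma_{\mathcal A}\alpha)(s_{j+1})\qquad\text{for all }j.$$
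It is therefore a ring automorphism. It permutes the primitive central idempotents, of which there are at most $M$, so its $M!$-th power fixes them. $\square$

### 2.5 A proof of the main theorems

Now let $(X,f)$ be a member over $\overline{\mathbb Q}$. Each embedding $\iota:\overline{\mathbb Q}\to\mathbf k$ gives a $\mathbf k$-point of $S$, and a functor $\mathbf D_\iota$ as above. Let $\operatorname{av}_\iota(\mathcal E)$ be the average of the Hodge indices of $\mathbf D_\iota(\mathcal E)$, counted with multiplicity. Let $c$ be a complex conjugation of $\overline{\mathbb Q}$.

**Lemma 6** (compare [15, §2]). *For nonzero stable $\mathcal E\subset W$, we have $\operatorname{av}_\iota(\mathcal E)+\operatorname{av}_{\iota c}(\mathcal E)=w$.*

*Proof.* The character $\det\mathcal E$ is de Rham above $\ell$, so it comes from an algebraic Hecke character [21]. By the Weil conjectures its weight is $w\dim\mathcal E$. The exponents of an algebraic Hecke character at $\iota$ and $\iota c$ add up to its weight. $\square$

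Call a stable subspace $\mathcal E\subset W$ *balanced* if $w/2$ is the only Hodge index of $\mathbf D_\iota(\gamma\mathcal E)$, for all $\iota$ and $\gamma$. From now on $n$ is divisible by a sufficiently large bounded power of $\ell$.

**Proposition 7.** *A balanced subspace is vertical, and $G'$ acts trivially on it.*

*Proof.* Put $p=w/2$. The Galois group preserves the spaces of central tensors, so it normalizes $G$. Hence the $G$-span of $\mathcal E$ is stable. By Theorem 4, all Hodge indices of this span and of its conjugates are at least $p$. By Lemma 6 they all equal $p$. So we may assume that $\mathcal E$ is $G$-invariant.

Fix $\iota$. Each $\mathbf D_\iota(\sigma^j\mathcal E)$ is the fibre at $s_j$ of a difference submodule $\mathcal E_j\subset\mathcal W$. Theorem 4, applied to $\sigma^j\mathcal E$, shows that $\mathcal E_j\subset F^p_{I'}$ for all intervals $I'$.

Suppose that $\mathcal E_0$ has a simple constituent $\mathcal B$ that is not a $\delta_\lambda$. Take $I,I'$ as in Proposition 2(3), and choose $j$ divisible by $M!$ with $s_j\in I$. By (2) and Lemma 5, $\mathcal E_j$ contains a copy $\mathcal B_1$ of $\mathcal B$. Since $\mathcal E$ is balanced, $p_I^++q(\mathcal B_1)=p$. Since $\mathcal B_1\subset F^p_{I'}$, we have $p^-_{I'}+q(\mathcal B_1)\geq p$. This contradicts $p_I^+>p_{I'}^-$.

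So $\mathcal E_0$ is a sum of modules $\delta_\lambda$. Its fibre is vertical by Proposition 2(2), and $G_{s_0}$ acts on it through characters. Both statements pass to $\mathcal E$ by comparison. $\square$

*Proof of Theorem A.* A nonzero Tate class spans a balanced line. $\square$

**Proposition 8.** *Every stable line $\mathcal L$ in a tensor space of type $(d,d)$ is fixed by $G'$.*

*Proof.* Let $\mathcal N$ be the $G'$-span of $\mathcal L$, which is stable. Fix $\iota$, and let $p_\iota$ be the smallest Hodge index of $\mathbf D_\iota(\mathcal N)$.

Consider the disjoint union of $(X_\iota,f)$ and $(X_{\iota c},1/f)$. It belongs to a family over $S\times S$. Inverting $f$ compensates for the action of $c$ on $\mu_n$. So one eigenspace of this union is the direct sum of two copies of $V$, on which the local Galois group acts through $\iota$ and $\iota c$ respectively.

The line $\mathcal L\otimes\mathcal L$ lies in its tensor space of type $(2d,2d)$. By Lemma 6, this line and all its conjugates have Hodge index $0$. Let $J$ be the derived group of the identity component of the Tannakian group of the union. Theorem 4 gives
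$$g\,\mathbf D_\iota(\mathcal L)\otimes g\,\mathbf D_{\iota c}(\mathcal L)\subset F^0\qquad\text{for all }g\in J.$$

The connected group $J$ surjects onto the group $G'$ of each of the two pieces. For general $g$, the two factors above therefore have indices $p_\iota$ and $p_{\iota c}$. Hence
$$p_\iota+p_{\iota c}\geq0=\operatorname{av}_\iota(\mathcal N)+\operatorname{av}_{\iota c}(\mathcal N).$$
A minimum is at most an average, so $\mathbf D_\iota(\mathcal N)$ has a single Hodge index. The same argument applies to every conjugate $\gamma\mathcal L$.

Let $\mathfrak a$ be the sum of the simple ideals of $\operatorname{Lie}G'$ that act nontrivially on $\mathcal N$. It is stable and embeds equivariantly in $\operatorname{End}\mathcal N$, whose only Hodge index is $0$. So $\mathfrak a\subset\operatorname{End}V$ is balanced. By Proposition 7, $G'$ acts trivially on $\mathfrak a$, which forces $\mathfrak a=0$. $\square$

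*Proof of Theorem B.* Put $\mathfrak h=\operatorname{Lie}\Gamma$ and $\mathfrak g=\operatorname{Lie}G'$. We have seen that $\Gamma$ normalizes $G$, hence also $G'$.

Apply Proposition 8 to the line $\det\mathfrak h$, whose type is bounded, and to every line in the commutant of $\mathfrak h$ in $\operatorname{End}V$. It shows that $\mathfrak g$ normalizes $\mathfrak h$ and commutes with the commutant of $\mathfrak h$.

Let $\mathfrak g_1$ be a simple ideal of $\mathfrak g$. Then $[\mathfrak g_1,\mathfrak h]\subset\mathfrak g_1\cap\mathfrak h$, and this intersection is an ideal of $\mathfrak g_1$. If it were zero, $\mathfrak g_1$ would lie in the commutant of $\mathfrak h$ and so commute with itself, which is impossible. Hence $\mathfrak g_1\subset\mathfrak h$, and so $G'\subset\Gamma$.

Finally, $\mathfrak h$ lies in the sum of $\mathfrak g$ and its centralizer. If $G'$ is irreducible, that centralizer consists of scalars. $\square$

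## 3 On the propagation of an $\ell$-adic incidence condition

Let $Q$ be a power of $\ell$, and let $P\geq Q$ lie in $|\mathbb C_\ell^\times|$. Write $\mathcal O_P$ for the ring of analytic functions on the disc $|z|\leq P$.

**Definition.** A sequence $u:\mathbb Z\to\mathbb C_\ell$ is *$(N,Q,P)$-admissible* if
$$u(j)=c\,\Theta^j\,Y(j/Q)\,v(j/Q),$$
where, for some $\nu\leq N$:

* $c$ is a constant row vector, and $v$ is a column of $\nu$ polynomials of degree at most $N$;
* $\Theta\in\mathrm{GL}_\nu(\mathbb C_\ell)$ is diagonal, and $Y\in\mathrm{GL}_\nu(\mathcal O_P)$;
* $\Theta^QY(z+1)=Y(z)A(z)$, where the entries of $A$ are rational functions of degree at most $N$.

Shifting $j$, multiplying by a constant, or applying an isometric automorphism of $\mathbb C_\ell$ preserves admissibility with the same $N$. Direct sums and tensor products show that sums and products of admissible sequences are admissible, with a new $N$ depending only on the old ones.

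**Theorem 9.** *Given $N$ and $M$ there is an integer $L_0$, and for every $Q$ there is a radius $P$, with the following property.*

*Let $E$ be a $\mathbb C_\ell$-vector space of dimension at most $M$. Let $\tilde\sigma$ be a bijection of $E$ that is semilinear for an isometric automorphism $\sigma$ of $\mathbb C_\ell$. Let $\mathcal F(j)\subset E$ be the common kernel of linear forms $\phi_\alpha(j)$, and suppose that $j\mapsto\phi_\alpha(j)(x)$ is $(N,Q,P)$-admissible for every $\alpha$ and every $x\in E$.*

*If $\tilde\sigma^jx\in\mathcal F(j)$ for $L_0$ consecutive integers $j$, then this holds for all $j\in\mathbb Z$.*

It is essential that $L_0$ does not depend on $Q$. The theorem follows from a zero estimate with the same feature.

### 3.1 A zero estimate

We first compare a Casoratian with a product of Wronskians. The bound on derivatives in the proof is in the style of Dwork and Robba [8].

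**Lemma 10.** *Let $V_1,\dots,V_t\subset\mathcal O_P$ be nonzero subspaces with bases $(\phi_{a,b})_b$ and total dimension $\nu$. Let $0<\eta\leq1$, and let $\lambda_1,\dots,\lambda_t\in\mathbb C_\ell^\times$ satisfy*
$$|\lambda_a-\lambda_{a'}|\geq\eta\max(|\lambda_a|,|\lambda_{a'}|)\qquad(a\neq a').$$
*Suppose that $0<|h|/P<(\eta/\ell^2)^{\nu^2}$. Then*
$$\operatorname{Cas}(z)=\det\big(\lambda_a^l\,\phi_{a,b}(z+lh)\big)_{0\leq l<\nu,\ (a,b)}$$
*is nonzero. It has the same number of zeros on $|z|\leq P$ as the product of the Wronskians $\operatorname{Wr}(V_a)$.*

*Proof.* Give $\operatorname{Frac}\mathcal O_P$ the Gauss norm, for which $d/dz$ has norm at most $1/P$. Put $m_a=\dim V_a$. The monic differential operator of order $m_a$ annihilating $V_a$ is a product of factors $d/dz-g'/g$, and $|g'/g|\leq1/P$. Dividing $(d/dz)^n$ by this operator gives, for all $\phi\in V_a$,
$$\phi^{(n)}=\sum_{i<m_a}G_{n,i}\,\phi^{(i)},\qquad|G_{n,i}|\leq P^{i-n}.$$
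Since $|n!|\geq\ell^{-n}$, Taylor's formula becomes
$$\phi(z+lh)=\sum_{i<m_a}\frac{h^i\phi^{(i)}(z)}{i!}\,(l^i+\epsilon_{a,l,i}),\qquad|\epsilon_{a,l,i}|\leq\ell^\nu|h|/P.$$
The errors lie in the completed fraction field and do not depend on $\phi$. So $\operatorname{Cas}$ is a nonzero constant times
$$\det\big(\lambda_a^l(l^i+\epsilon_{a,l,i})\big)\cdot\prod_a\operatorname{Wr}(V_a).$$

Let $\Pi$ be the product, over all unordered pairs of columns, of the larger of the two values $|\lambda_a|$. Every term in the expansion of this determinant that contains an error has norm at most $\Pi\,\ell^\nu|h|/P$. Without the errors it is the confluent Vandermonde determinant
$$\pm\prod_a\Big(\lambda_a^{m_a(m_a-1)/2}\prod_{i<m_a}i!\Big)\prod_{a<a'}(\lambda_a-\lambda_{a'})^{m_am_{a'}}.$$
This has norm at least $\Pi(\eta/\ell)^{\nu^2}$, which is strictly larger.

Thus $\operatorname{Cas}$ is a nonzero constant times $(1+\epsilon)\prod_a\operatorname{Wr}(V_a)$, with $|\epsilon|<1$. The two functions therefore have the same Weierstrass degree. $\square$

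**Proposition 11.** *Given $N$ there is an integer $L$, and for every $Q$ there is a radius $P$, such that an $(N,Q,P)$-admissible sequence with $L$ consecutive zeros is identically zero.*

*Proof.* **Choosing a scale.** Put $P_0=Q$, $P_{i+1}=(\ell^4P_i)^{N^4+1}$ and $P=P_{N^2}$. Write $\Lambda=\Theta^Q$ and
$$d(\lambda,\lambda')=|\lambda-\lambda'|/\max(|\lambda|,|\lambda'|).$$
Fewer than $N^2$ distances occur between distinct diagonal entries of $\Lambda$. So for some $i<N^2$, none of them lies in $(\ell^{-2}/P_{i+1},\ \ell^{-2}/P_i]$. Put $\eta=\ell^{-2}/P_i$, and work on the disc of radius $P_{i+1}$.

Being at distance at most $\ell^{-2}/P_{i+1}$ is an equivalence relation. Let $\Lambda'$ be obtained by replacing each entry of $\Lambda$ with a representative of its class. Then $(\Lambda/\Lambda')^z$ is analytic and invertible on our disc. Replace $Y$ by $(\Lambda/\Lambda')^zY$ and $\Theta$ by $\Theta(\Lambda/\Lambda')^{-1/Q}$. This changes neither $u$ nor $A$.

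We may thus assume that distinct entries of $\Lambda$ are at distance at least $\eta$. The same then holds for distinct entries of $\Theta$. Either their $Q$-th powers differ, and taking powers does not increase distances, or their ratio is a nontrivial $\ell$-power root of unity. Lemma 10 now applies whenever $|h|\leq Q$ and the total dimension is at most $N^2$.

**Bounding the Wronskians.** Put $y=Yv$, which we may assume is nonzero. For each entry $\lambda$ of $\Lambda$, let $V_\lambda$ be the span of the coordinates of $y$ at which that entry occurs. Discard the spaces that are zero, and put $\nu_0=\sum\dim V_\lambda\leq N$.

For $l\geq0$ we have
$$\Lambda^ly(z+l)=Y(z)v_l(z),\qquad v_l(z)=A(z)\cdots A(z+l-1)\,v(z+l).$$
Consider the matrix whose columns are $\Lambda^ly(z+l)$ for $l<\nu_0$. All its maximal minors are constant multiples of the Casoratian of the $V_\lambda$ with step $h=1$. That Casoratian is nonzero by Lemma 10, and occurs as one of the minors.

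Since $Y$ is invertible, $v_0\wedge\dots\wedge v_{\nu_0-1}$ is nonzero and divisible by this Casoratian. Its coordinates are rational functions of degree bounded in terms of $N$. By Lemma 10, $\prod_\lambda\operatorname{Wr}(V_\lambda)$ therefore has at most $Z$ zeros, where $Z$ depends only on $N$.

**Changing the step.** Group the terms of $u$ according to the distinct entries $\kappa$ of $\Theta$:
$$u(j)=\sum_\kappa\kappa^j\phi_\kappa(j/Q),\qquad\phi_\kappa\in V_{\kappa^Q}.$$
Apply Lemma 10 to the pairs $(\kappa,V_{\kappa^Q})$, with step $h=1/Q$. Their total dimension is at most $N^2$, and the new Casoratian has at most $NZ$ zeros.

Take $L=NZ+N^2$. Among $L$ consecutive zeros of $u$ there is a $j_0$, followed by at least $N^2-1$ further zeros, such that the new Casoratian does not vanish at $j_0/Q$. The resulting invertible linear system forces every $\phi_\kappa$ to be zero. $\square$

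### 3.2 A proof of the propagation theorem

For $D\geq0$, put
$$\mathcal K_D(j)=\bigcap_{t=0}^D\tilde\sigma^{-(j+t)}\mathcal F(j+t),\qquad\delta_D=\min_{j\in\mathbb Z}\dim\mathcal K_D(j).$$
The space $\tilde\sigma^j\mathcal K_D(j)$ is cut out by the linear forms
$$x\longmapsto\sigma^{-t}\big(\phi_\alpha(j+t)(\tilde\sigma^tx)\big),\qquad0\leq t\leq D.$$
Their values are $(N,Q,P)$-admissible in $j$. The minors of the matrix of these forms have size at most $M$. They are therefore $(N',Q,P)$-admissible, with $N'$ depending only on $N$ and $M$, and not on $D$.

Let $L$ and $P$ be given by Proposition 11 for $N'$. Then, for each $D$, the minimum $\delta_D$ is attained in every block of $L$ consecutive integers.

The sequence $\delta_D$ is nonincreasing and lies between $0$ and $M$. So we can choose $D\leq ML$ with $\delta_D=\delta_{D+L}$. Call $j$ *good* if $\dim\mathcal K_D(j)=\delta_D$. Consecutive good integers $j<j'$ satisfy $j'\leq j+L$, so
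$$\mathcal K_{D+L}(j)\subset\mathcal K_D(j)\cap\mathcal K_D(j').$$
The left side has dimension at least $\delta_D$. Hence $\mathcal K_{D+L}(j)=\mathcal K_D(j)=\mathcal K_D(j')$.

All good $j$ therefore give the same space $\mathcal K$. The ranges $[j,j+D+L]$ with $j$ good cover $\mathbb Z$, so
$$\mathcal K=\bigcap_{j\in\mathbb Z}\tilde\sigma^{-j}\mathcal F(j).$$
Finally, any block of $L_0=(M+1)L$ consecutive integers contains a range $[j,j+D]$ with $j$ good. So the vector $x$ of Theorem 9 lies in $\mathcal K$. $\square$

## 4 Explicit examples

Throughout this section $n$ is divisible by $\ell^k$, with $k$ depending only on the family and on $\ell$. The *new part* of $H^*(X_n)$ is the sum of the eigenspaces of the faithful characters of $\mu_n$.

**Corollary 12.** *For every member of a family of fibred surfaces $X\to\mathbb P^1$, each Tate class in the new part of $H^2(X_n)(1)$ is a linear combination of classes of fibre components. In particular, the Tate conjecture holds for the new part.*

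*Proof.* By Theorem A, such a class vanishes on the complement of finitely many fibres. On a smooth surface, the kernel of this restriction is spanned by the components of the removed curves. $\square$

Next we compute $G$ in a common situation. Call $\lambda_1,\dots,\lambda_r\in\mathbf k^\times$ a *Sidon set* if $r\geq2$ and the ratios $\lambda_a/\lambda_b$ with $a\neq b$ are pairwise distinct. The following argument is a form of Gabber's torus trick; compare [12, Chapters 16–17].

**Lemma 13.** *Suppose that $\mathcal H=\mathfrak M(\mathcal M)$, with $\mathcal M$ simple and regular holonomic. Suppose that the singular points of $\mathcal M$ in $\mathbb G_m$ form a Sidon set $\lambda_1,\dots,\lambda_r$, and that each has a one-dimensional space of vanishing cycles. Then $G\supset\mathrm{SL}_r$.*

*Proof.* By the stationary phase formula [11, Theorem 4], $\mathcal H\otimes\mathbf k((1/s))$ is a sum of $r$ lines on which $\tau$ acts by $\lambda_a+O(1/s)$. An invariant tensor has components only where the corresponding monomial in the $\lambda_a$ equals $1$. So, after extending scalars, $G$ contains $\operatorname{diag}(\lambda_a)$. By the Sidon condition, $\operatorname{Lie}G$ is then spanned by diagonal matrices and some of the elementary matrices $E_{ab}$.

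The group $G$ is irreducible, and $G/G^\circ$ is cyclic [19, Proposition 1.20]. If $G^\circ$ were reducible, Clifford theory would make $\mathcal H$ isomorphic to its twist by a nontrivial rank one module of finite order. Such a module is $\delta_\zeta$ for a root of unity $\zeta\neq1$. Multiplication by $\zeta$ would then permute the $\lambda_a$, contradicting the Sidon condition.

So $\operatorname{Lie}G$ is irreducible. The directed graph of the $E_{ab}$ that it contains is therefore strongly connected. Taking brackets shows that it contains all of them. $\square$

For $X:y^2=g(x)$ and $f=x$, the module $\mathcal M$ is the quadratic character ramified at the roots of $g$. Lemma 13 and Theorem B therefore prove the assertion of Example 1.

For higher dimensions, let $X\to\mathbb P^1$ be obtained from a Lefschetz pencil on a smooth connected projective $m$-fold by blowing up the axis. Assume that the fibres over $0$ and $\infty$ are smooth, and that the vanishing cycles are nonzero. Let $\lambda_1,\dots,\lambda_r$ be the critical values. We take $X_n$ to be the pullback of $X$ along $t\mapsto t^n$, which is smooth. Pencils of hypersurfaces of degree at least $3$ give the varieties
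$$F_0(x)=t^nF_1(x)\quad\text{in }\mathbb P^m\times\mathbb P^1.$$

**Corollary 14.** *For all such pencils of bounded degree in a fixed projective space over $\overline{\mathbb Q}$, the following hold.*

1. *The new part of $H^*(X_n)$ contains no nonzero Tate class. Hence all Tate classes in the tower $(X_{\ell^j})_j$ come from one bounded level.*
2. *If the critical values form a Sidon set, then the monodromy group of every new eigenspace of $H^m(X_n)$ contains $\mathrm{SL}_r$.*

*Proof.* By Picard–Lefschetz theory, the direct images of $\mathcal O_X$ are constant apart from one simple summand $\mathcal M$. This is the middle extension of the vanishing cohomology, and it has one vanishing cycle at each $\lambda_a$.

Constant modules have zero transform. So $\mathcal H$ vanishes for $i\neq m$, and equals $\mathfrak M(\mathcal M)$ for $i=m$. In particular it contains no $\delta_\lambda$, and there are no nonzero vertical classes. The group $\mu_n$ acts trivially on the fibres over $0$ and $\infty$, so $V_\chi$ is the $\chi$-eigenspace of $H^i(X_n)$.

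Now (1) follows from Theorem A, and (2) follows from Lemma 13 and Theorem B. $\square$

**Remark.** For $r\geq2$, the Sidon condition is Zariski open, and any Lefschetz pencil satisfies it after a general choice of the points $0$ and $\infty$. On this open set of pencils, Corollary 14(2) leaves no exceptional algebraic member, of any degree or height. For each such member, the Chebotarev density theorem shows that a given nontrivial monomial in the ratios of the Frobenius eigenvalues on $V_\chi$ is a root of unity only for a set of primes of density zero.
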